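# Edge universality for Coulomb gases at high temperature in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Coulomb gas in dimension $d\ge3$, in a general confining potential, at an inverse temperature which is small but independent of the number of particles. We prove that the microscopic point process seen from any boundary point of the droplet converges. The limit depends on the potential, the point and the temperature only through the local plasma parameter $\varepsilon$. Its density agrees with the boundary layer of the thermal equilibrium measure up to a factor $1+O(\varepsilon^{2/d})$, uniformly in space. We also prove a central limit theorem for test functions which cross the boundary, with the surface term predicted by Jancovici.

**Résumé.** Pour le gaz de Coulomb en dimension $d\ge3$, à température fixée assez haute, on montre que le processus microscopique vu d'un point du bord converge vers une limite universelle. On décrit la densité de cette limite et ses fluctuations à grande échelle.

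## 1. Introduction

### 1.1. Setting of the problem

Let $d\ge3$ and $\mathsf g(x)=|x|^{2-d}$, and define $c_d$ by $-\Delta\mathsf g=c_d\delta_0$. The Coulomb gas in the potential $V$ is the probability measure
$$d\mathbb P_{N,\beta}\propto\exp\Big(-\beta N^{\frac2d-1}\Big[\sum_{i<j}\mathsf g(x_i-x_j)+N\sum_{i=1}^NV(x_i)\Big]\Big)dx_1\cdots dx_N .\tag{1.1}$$
We keep $\beta$ fixed, so that energy and entropy both matter at the interparticle scale $N^{-1/d}$.

As $N\to\infty$ the particles fill the *droplet* $\Sigma$, which is the support of the equilibrium measure $\mu_\infty$. For a suitable constant $c_\infty$, the function
$$\zeta:=\mathsf g*\mu_\infty+V-c_\infty$$
is nonnegative, vanishes on $\Sigma$, and solves an obstacle problem. A finer approximation of the density is the *thermal equilibrium measure*, the probability density $\mu_\theta$ solving
$$\mathsf g*\mu_\theta+V+\theta^{-1}\log\mu_\theta=c_\theta,\qquad\theta:=\beta N^{2/d}.\tag{1.2}$$
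Armstrong and Serfaty [AS] showed that $\mu_\theta$ replaces the jump of $\mu_\infty$ across $\partial\Sigma$ by a layer of width $\theta^{-1/2}$. For fixed $\beta$ this width is a constant multiple of the interparticle distance, so no law of large numbers is available inside the layer. We ask whether the particles there have a limit law, and whether it is universal.

Edge universality is known for one-dimensional log gases [BEY], and in the plane at the determinantal temperature [HW]. For $d\ge3$ and fixed $\beta$ we know of no potential for which the edge limit was known to exist. The local laws of [AS2] hold away from $\partial\Sigma$. So does the central limit theorem of [S], which is moreover conditional when $d\ge3$. Thoma [T] proved tightness and confinement at all temperatures, and lists the microscopic behavior at the boundary as an open problem. Lambert [L] obtained Poisson statistics at the edge in the mean-field regime, where $\theta$ stays bounded.

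At high temperature, Debye screening in the bulk was proved by cluster expansion in [BF, I], under special boundary conditions. Boursier and Leblé [BL] recently established a fluid phase for the planar gas. A free surface brings a further difficulty, see [FK]. The field propagates through the vacuum, so screening is incomplete, and Jancovici [J] predicted that correlations along the surface decay only like $|x|^{-d}$.

We compare the gas with a Yukawa gas of mass $m$ built on the same thermal equilibrium measure. For $m>0$, local statistics depend only on the nearby part of that measure. We show that their derivative with respect to $m^2$ is integrable at $0$, uniformly in $N$ and up to the boundary. Both facts follow from one weighted covariance inequality.

That inequality starts from the commutation identity for birth-and-death dynamics of [KL, BCDP, KKO], used in the manner of Helffer and Sjöstrand [HS]. The idea of exploiting positive definiteness of the Mayer function in this identity is from [KKO]; see [GJM, W] for recent developments. Here the Mayer function is neither integrable nor positive definite, and the birth rate has no bound uniform in $N$. We handle these points with Agmon-type weights, a Lyapunov function, and a mean value inequality in the spirit of [T]. The massive approximation is borrowed from stochastic homogenization [GO].

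### 1.2. Assumptions and results

We assume that
$$V\in C^2,\qquad\lim_{|x|\to\infty}V=+\infty,\qquad\int e^{-V}<\infty,\qquad\Lambda:=\sup\Delta V<\infty.\tag{1.3}$$
We also assume that $\Sigma$ is the closure of an open set and that, for some $\alpha>0$,
$$\partial\Sigma\in C^{1,1},\qquad\Delta V\ge\alpha\ \text{ near }\Sigma,\qquad\zeta\ge\alpha\min(\operatorname{dist}(\cdot,\Sigma)^2,1).\tag{1.4}$$
Except for $\Lambda<\infty$, these are the hypotheses of [AS]. They give $\mu_\infty=c_d^{-1}\Delta V\,\mathbf 1_\Sigma$. We use the following from [AS, Theorem 1 and Lemma 2.2]. For large $\theta$, the density $\mu_\theta$ is bounded and continuous, solves (1.2), and satisfies
$$\|\mathsf g*(\mu_\theta-\mu_\infty)-c_\theta+c_\infty\|_{L^\infty}\le C/\theta.$$
Equivalently,
$$C^{-1}e^{-\theta\zeta}\le\mu_\theta\le Ce^{-\theta\zeta}\quad\text{in }\mathbb R^d.\tag{1.5}$$

The *plasma parameter* at $x_0\in\Sigma$ is
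$$\varepsilon(x_0):=c_d\,\beta^{d/2}\,\Delta V(x_0)^{\frac{d-2}2}.$$
Let $H=\{y:y\cdot e_d<0\}$. Let $u_*$ be the unique solution (see Lemma 5.1) of
$$u_*''=1-e^{-u_*}\ \text{ on }\mathbb R,\qquad u_*(t)-\tfrac12t_+^2\ \text{ bounded}.\tag{1.6}$$

A *local observable* is a measurable function $F$ of a point configuration $X$, with $|F|\le1$, which depends only on the points in some ball. Convergence *locally in total variation* means that, for each ball, the expectations of these observables converge uniformly. We write $X(f)=\sum_{x\in X}f(x)$ and $\langle x\rangle=1+|x|$.

**Theorem 1.** *For each $d\ge3$ there exist $\varepsilon_0>0$ and point processes $(\Pi_\varepsilon)_{0<\varepsilon\le\varepsilon_0}$ in $\mathbb R^d$ with the following property. Assume (1.3)–(1.4) and fix $\beta>0$ such that*
$$c_d\,\beta^{d/2}\Lambda^{\frac{d-2}2}\le\varepsilon_0.\tag{1.7}$$
*Let $x_0\in\partial\Sigma$, and choose the axes so that the outer normal at $x_0$ is $e_d$. Then, under $\mathbb P_{N,\beta}$, the configuration*
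$$\big\{\sqrt{\theta\Delta V(x_0)}\,(x_i-x_0):1\le i\le N\big\}\tag{1.8}$$
*converges locally in total variation to $\Pi_{\varepsilon(x_0)}$ as $N\to\infty$. Moreover:*

*(i) $\Pi_\varepsilon$ is invariant under the isometries of $\mathbb R^d$ which preserve $H$.*

*(ii) For every $k$, its $k$-point correlation function equals, almost everywhere in $(\mathbb R^d)^k$,*
$$\varepsilon^{-k}\exp\Big(-\sum_{i}u_*(y_i\cdot e_d)-\frac{\varepsilon}{c_d}\sum_{i<j}\mathsf g(y_i-y_j)+O(k^2\varepsilon^{2/d})\Big),$$
*where the implicit constant depends only on $d$.*

*(iii) Local observables in $B_r(y)$ and $B_r(y')$ have covariance at most $C(d,\varepsilon,r)\langle y-y'\rangle^{-1/3}$ in absolute value.*

*(iv) Seen from $-te_d$, the process $\Pi_\varepsilon$ converges as $t\to\infty$ to an isometry-invariant process $\Pi_\varepsilon^{\rm bulk}$. If $x_0$ is instead interior to $\Sigma$, then (1.8) converges to $\Pi^{\rm bulk}_{\varepsilon(x_0)}$.*

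No averaging over $x_0$ and no subsequence is involved, and $\Sigma$ need not be connected. By (ii), the limit is not Poisson.

For a set $A$, let
$$\mathcal D_A(f):=\min\Big\{\int_{\mathbb R^d}|\nabla h|^2:\ h\in\dot H^1(\mathbb R^d),\ h=f\text{ in }A\Big\}.$$

**Theorem 2.** *Let $f\in C_c^2(\mathbb R^d)$.*

*(a) Under $\Pi_\varepsilon$, the variable $\ell^{1-d/2}X(f(\cdot/\ell))$, minus its mean, converges in law as $\ell\to\infty$ to a centered Gaussian of variance $\varepsilon^{-1}\mathcal D_H(f)$.*

*(b) Assume (1.3), (1.4) and (1.7). Under $\mathbb P_{N,\beta}$, the variable $N^{\frac1d-\frac12}\sum_if(x_i)$, minus its mean, converges in law to a centered Gaussian of variance $(c_d\beta)^{-1}\min_{t\in\mathbb R}\mathcal D_\Sigma(f+t)$.*

For a dimensional constant $C_d$ one has
$$\mathcal D_H(f)=\int_H|\nabla f|^2+C_d\iint_{\partial H\times\partial H}\frac{(f(x)-f(y))^2}{|x-y|^d}.$$
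Thus (a) is Jancovici's law in integrated form. Part (b) is the analogue of the planar theorems with boundary term of [RV, AHM, LS]. We do not prove the pointwise form of Jancovici's law, and our method says nothing about large $\beta$, where crystallization is expected.

Section 2 collects facts on kernels and weights, and Section 3 proves the covariance inequality. Section 4 uses it to compare the gas with its mean-field density. Section 5 identifies the boundary layer of $\mu_\theta$. In Section 6 we remove the mass and construct $\Pi_\varepsilon$. Up to that point the number of particles is random. Section 7 treats the fluctuations and returns to (1.1).

## 2. Kernels and weights

Throughout, $0\le m\le1$ and $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0\le1$ is small depending only on $d$. Until the end of Section 4.1, the constants $C,c>0$ depend only on $d$.

Let $\mathcal L=-\Delta+m^2$, let $g_m$ be its Green function, and put $g=g_0=\mathsf g/c_d$. We use the standard facts
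$$c\,g\,e^{-m|x|}\le g_m\le g,\qquad|\nabla^kg_m|\le C|x|^{2-d-k}e^{-\frac34m|x|}\ \ (k\le2),\qquad\int g_m=m^{-2}.\tag{2.1}$$
The potential of a unit charge spread on a sphere is radially nondecreasing inside the sphere. Outside, it is $g_m$ times a constant which is at least $1$. Hence, for $r\le1$, a suitable multiple $\eta_r$ of the standard radial mollifier supported in $B_r$ satisfies
$$\int\eta_r\le1,\qquad 0\le b_r:=g_m-g_m*\eta_r\le g\mathbf 1_{B_r}.\tag{2.2}$$

Define
$$K:=\varepsilon^{-1}(1-e^{-\varepsilon g_m}),\qquad J:=g_m-K.$$
Then $0\le J\le\min(g_m,\varepsilon g_m^2)\le\varepsilon^{1/d}g^{1+1/d}$. With a fixed smooth radial cutoff, write $J=J_1+J_2$, where $J_1$ is supported in $B_2$ and $J_2$ vanishes in $B_1$. By (2.1),
$$\|J_1\|_{L^1}\le C\varepsilon^{1/d},\qquad|\mathcal LJ_2|\le C\varepsilon\langle x\rangle^{2-2d}e^{-m|x|},\qquad J_1+|\nabla J_2|+mJ_2\le Cg_m\langle x\rangle^{-2}.\tag{2.3}$$

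We fix the exponents
$$\delta=\frac1{2d+1},\qquad\gamma=\frac\delta{14},\qquad a=\frac{d-2-\gamma}2>\frac13,\qquad\kappa=\frac{2a}{d-2}\in\Big(\frac12,1\Big).$$
A *weight* is a positive, locally Lipschitz function $w$ such that, for some $y_0$,
$$|\nabla\log w(x)|\le\max\big(a\langle x-y_0\rangle^{-1},\kappa m\big).$$
If $w$ is a weight, so are $1/w$ and $\min(w,T)$ for $T>0$. Integrating along a segment gives
$$w(x+y)\le\langle y\rangle^{2a}e^{m|y|}w(x).\tag{2.4}$$
Set
$$\|f\|_w^2:=\int w^2(|\nabla f|^2+m^2f^2).$$
We write $\|f\|$ when $w=1$, and denote by $\dot H^1_m$ the completion of $C^\infty_c$ for that norm.

**Lemma 2.1.** *Let $w$ be a bounded weight, $\sigma\in L^1\cap L^\infty$, $\psi=g_m*\sigma$ and $f\in\dot H^1_m$. Then*
$$\|\psi\|_w^2\le C\int w^2\sigma\psi,\qquad\Big|\int w^2\sigma f\Big|\le C\|\psi\|_w\|f\|_w,\qquad\|J_2*\sigma\|_w\le C\varepsilon\|\psi\|_w.$$

*Proof.* Hardy's inequality gives $\|f\nabla w\|_{L^2}\le\kappa\|wf\|$. Hence $(1-\kappa)\|wf\|\le\|f\|_w\le2\|wf\|$. Since $\sigma=\mathcal L\psi$,
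$$\int w^2\sigma f=\int w^2(\nabla\psi\cdot\nabla f+m^2\psi f)+2\int wf\,\nabla w\cdot\nabla\psi .$$
This gives the second inequality. For $f=\psi$ the right side equals $\|w\psi\|^2-\|\psi\nabla w\|_{L^2}^2\ge(1-\kappa^2)\|w\psi\|^2$, which gives the first.

Finally $J_2*\sigma=(\mathcal LJ_2)*\psi$. By Minkowski's inequality, (2.3) and (2.4),
$$\|J_2*\sigma\|_w\le C\varepsilon\|\psi\|_w\int\langle y\rangle^{2-2d+2a}dy.$$
The integral is finite because $2a<d-2$. ∎

## 3. A weighted covariance inequality

### 3.1. The grand canonical gas

An *activity* is a positive, continuous, bounded and integrable function $z$ with $\mathcal L\log z\le4$ in the sense of distributions. Let $\mathbb P$ be the law on finite sets $X\subset\mathbb R^d$ whose density, with respect to the Poisson process of intensity $z/\varepsilon$, is proportional to
$$\exp\Big(-\varepsilon\sum_{\{x,y\}\subset X}g_m(x-y)\Big).$$
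The number of points $|X|$ has all exponential moments. Put
$$\mu_X=\varepsilon\sum_{x\in X}\delta_x,\qquad\Xi=ze^{-g_m*\mu_X}\le z,\qquad D_xF(X)=F(X\cup x)-F(X).$$
The Georgii–Nguyen–Zessin identity, immediate here from the definition, reads
$$\mathbb E\sum_{x\in X}\Phi(x,X)=\frac1\varepsilon\,\mathbb E\int\Xi(x)\,\Phi(x,X\cup x)\,dx.\tag{3.1}$$

We call $F$ *tempered* if it is bounded by a polynomial in $|X|$. For a weight $w$, define
$$[F]_w^2:=\inf\ \mathbb E\Big(\|f\|_w^2+\int w^2\,\Xi\,h^2\Big).$$
The infimum runs over the decompositions $D_xF=f(x)+h(x)$, where $f$ and $h$ may depend on $X$ and $f\in\dot H^1_m$.

**Proposition 3.1.** *For every activity, every weight $w$, every tempered $F$ and every $G\in L^2(\mathbb P)$,*
$$|\operatorname{Cov}(F,G)|\le\frac C\varepsilon\,[F]_w\,[G]_{1/w}.\tag{3.2}$$

The proof uses the birth-and-death generator
$$\mathcal GF=\frac1\varepsilon\int\Xi(y)D_yF\,dy+\sum_{y\in X}\big(F(X\setminus y)-F(X)\big).$$
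By (3.1),
$$-\mathbb E[G\,\mathcal GF]=\frac1\varepsilon\,\mathbb E\int\Xi(y)\,D_yF\,D_yG\,dy.\tag{3.3}$$
Let $\mathcal G_x$ be the same operator with $\Xi(y)$ replaced by $\Xi_x(y):=\Xi(y)e^{-\varepsilon g_m(x-y)}$. Up to normalization, $\Xi(x)\mathbb P$ is the gas with $z$ replaced by $ze^{-\varepsilon g_m(x-\cdot)}$. Therefore
$$-\mathbb E[\Xi(x)\,G\,\mathcal G_xF]=\mathbb E[\Xi(x)\Gamma_x(F,G)],\qquad\Gamma_x(F,G):=\frac1\varepsilon\int\Xi_x(y)D_yF\,D_yG\,dy.\tag{3.4}$$

### 3.2. Control of large intensities

The intensity $\Xi$ is very large inside a hole of the configuration. Holes are refilled quickly, and the next lemma turns this into an estimate.

**Lemma 3.2.** *Let $S(x)=\sup_{B_2(x)}\Xi$. For every $x$ and every tempered $\omega$,*
$$\mathbb E[\Xi(x)S(x)\omega^2]\le C\,\mathbb E\big[\Xi(x)\big(\omega^2+\Gamma_x(\omega,\omega)\big)\big].$$

*Proof.* *Step 1. A pointwise bound.* Let $\phi=(\mathcal L+1)^{-1}\eta_1$. Then $0<\phi\le C$, and $\phi(y+y')\le C\phi(y)$ for $|y'|\le2$.

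We have $\mathcal L\log\Xi\le4-\mu_X$. The function $U=\eta_1*\log\Xi$ is smooth and bounded above. By (2.2),
$$\log\Xi-U=b_1*\mathcal L\log\Xi\le C.$$
For any constant $t\ge0$ we have $\log\Xi\le t+e^{-t}\Xi$, and so
$$(\mathcal L+1)U\le4+t+e^{-t}\eta_1*\Xi-\eta_1*\mu_X.$$
The maximum principle gives $U\le4+t+e^{-t}\phi*\Xi-\phi*\mu_X$. At each point we now choose $e^t=1+\phi*\Xi$, and obtain
$$\Xi\le C(1+\phi*\Xi)\,e^{-\phi*\mu_X}.$$

Fix $x$, and put $n=1+\phi*\mu_X(x)$ and $B=\phi*\Xi_x(x)$. The last inequality yields $S(x)\le C(1+\phi*\Xi(x))/n$. The set $\{\varepsilon g_m>1\}$ lies in $B_2$ and has volume at most $C\varepsilon$, so $\phi*\Xi(x)\le eB+C\varepsilon S(x)$. As $S(x)$ is finite and $\varepsilon_0$ is small,
$$S(x)\le C(1+B/n).\tag{3.5}$$

*Step 2. A Lyapunov function.* We may assume $\varepsilon\phi\le\frac12$. Since $n\ge1$,
$$-n\,\mathcal G_x\frac1n=\int\frac{\Xi_x(y)\phi(x-y)}{n+\varepsilon\phi(x-y)}dy-\sum_{y\in X}\frac{\varepsilon\phi(x-y)}{n-\varepsilon\phi(x-y)}\ge\frac B{2n}-2 .$$
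The elementary inequality $(\frac1{n'}-\frac1n)(n'\omega'^2-n\omega^2)\le(\omega'-\omega)^2$ gives $\Gamma_x(1/n,n\omega^2)\le\Gamma_x(\omega,\omega)$. By (3.4),
$$\mathbb E\Big[\Xi(x)\omega^2\Big(\frac B{2n}-2\Big)\Big]\le\mathbb E[\Xi(x)\Gamma_x(\omega,\omega)].$$
Together with (3.5), this proves the lemma. ∎

### 3.3. Proof of Proposition 3.1

*Step 1. The Helffer–Sjöstrand equation.* Let $X_t$ be the jump process generated by $\mathcal G$, and let $T$ be its hitting time of the empty configuration. The total birth rate is at most $\varepsilon^{-1}\int z$, so $|X_t|$ is dominated by an immigration-death chain. It follows that
$$\Phi(X):=\mathbf E_X\int_0^T(F(X_t)-\mathbb EF)\,dt$$
is tempered. The equation $-\mathcal G\Phi=F-\mathbb EF$ holds for $X\ne\emptyset$ by the Markov property. It also holds at $\emptyset$, because both sides have mean zero and $\mathbb P(\emptyset)>0$.

Set
$$\omega_x=D_x\Phi,\qquad\sigma(x)=\Xi(x)\omega_x,\qquad\psi=g_m*\sigma.$$
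Adding a point at $x$ turns $\Xi$ into $\Xi_x$, and $D_y\Phi(X\cup x)=\omega_y+D_y\omega_x$. The death of the added point contributes $-\omega_x$. Hence
$$D_x\mathcal G\Phi=\mathcal G_x\omega_x-\omega_x+\frac1\varepsilon\int(\Xi_x-\Xi)(y)\,\omega_y\,dy.$$
In other words,
$$\omega_x-\mathcal G_x\omega_x+\psi(x)=J*\sigma(x)+D_xF.\tag{3.6}$$

*Step 2. The energy estimate.* Suppose first that $w$ is bounded. Multiply (3.6) by $w^2\sigma$, integrate, and take expectations. Using (3.4),
$$I:=\mathbb E\int w^2\,\Xi\,\big(\omega_x^2+\Gamma_x(\omega_x,\omega_x)\big)dx+\mathbb E\int w^2\sigma\psi=\mathbb E\int w^2\sigma\,(J*\sigma+D_xF)\,dx .$$
All terms are finite, since $\Phi$ is tempered and $\Xi\le z\in L^1\cap L^\infty$. By Lemma 2.1, both terms of $I$ are nonnegative and $\mathbb E\|\psi\|_w^2\le CI$.

By $2|\omega_x\omega_y|\le\omega_x^2+\omega_y^2$, (2.3), (2.4) and Lemma 3.2,
$$\mathbb E\Big|\int w^2\sigma\,J_1*\sigma\Big|\le C\varepsilon^{1/d}\,\mathbb E\int w^2\,\Xi\,S\,\omega_x^2\,dx\le C\varepsilon^{1/d}I .$$
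By Lemma 2.1, the term with $J_2$ is at most $C\varepsilon I$, and the term with $D_xF$ is at most $CI^{1/2}[F]_w$. For small $\varepsilon_0$ we conclude that
$$\mathbb E\Big(\int w^2\,\Xi\,\omega_x^2\,dx+\|\psi\|_w^2\Big)\le C[F]_w^2.\tag{3.7}$$
Truncating $w$ and using monotone convergence extends (3.7) to all weights.

*Step 3. Duality.* If $D_xG=f+h$, then (3.3) gives
$$\varepsilon\operatorname{Cov}(F,G)=\mathbb E\int\sigma(f+h)=\mathbb E\int\big(\nabla\psi\cdot\nabla f+m^2\psi f+\Xi\,\omega_x h\big)dx.$$
The Cauchy–Schwarz inequality and (3.7) yield (3.2). ∎

## 4. Comparison with the mean-field density

### 4.1. Two-sided bounds

A *background* is a continuous integrable function $\rho$ with $0<\rho\le1$ and $-\Delta\log\rho\le2$. For $s\le0$, let $\mathbb P_{\rho,m,s}$ be the gas with
$$z=\rho\exp(s+g_m*\rho).$$
This is an activity, and in fact $\mathcal L\log z\le3$. We write
$$v=g_m*(\mu_X-\rho),\qquad\Xi=\rho e^{s-v},\qquad\bar\rho=\mathbb E\,\Xi,\qquad\bar v=\mathbb Ev.$$
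By (3.1), $\mathbb E\mu_X=\bar\rho$, so $\bar v=g_m*(\bar\rho-\rho)$. More generally, the $k$-point correlation function is
$$\varepsilon^{-k}\prod_{i<j}e^{-\varepsilon g_m(y_i-y_j)}\ \mathbb E\prod_i\Xi(y_i).\tag{4.1}$$

**Proposition 4.1.** *There is $s_0=C\varepsilon^{2/d}\le1$ such that $s\le\bar v\le(s+s_0)_+$. If $s\in[-s_0,0]$, then for all $y_1,\dots,y_k$, not necessarily distinct,*
$$\Big|\log\mathbb E\prod_{i=1}^k\frac{\Xi(y_i)}{\rho(y_i)}\Big|\le Ck^2\varepsilon^{2/d}.\tag{4.2}$$

*Proof.* Let $r=\varepsilon^{1/d}$. By (2.2), $v\ge\eta_r*v-Cr^2$. Up to a constant, $Y=\sum_i\eta_r*v(y_i)$ equals $X(f)$, where
$$f=\varepsilon\sum_i(g_m*\eta_r)(\cdot-y_i).$$
Since $\mathcal Lf\ge0$, the function $ze^{-tf}$ is an activity for all $t\ge0$. Proposition 3.1 for this activity gives
$$\partial_t^2\log\mathbb Ee^{-tY}\le C\varepsilon^{-1}\|f\|^2\le Ck^2\varepsilon r^{2-d}=Ck^2r^2.$$
Integrating twice, and using Jensen's inequality for the lower bound, we obtain
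$$-\sum_i\bar v(y_i)\le\log\mathbb Ee^{-\sum_iv(y_i)}\le-\sum_i\eta_r*\bar v(y_i)+Ck^2r^2.\tag{4.3}$$

The function $\bar v$ is continuous, tends to $0$ at infinity, and satisfies
$$\mathcal L\bar v=\bar\rho-\rho\ge\rho(e^{s-\bar v}-1).$$
It is therefore superharmonic on $\{\bar v<s\}$, and this set must be empty. Hence $\eta_r*\bar v\ge s$, and (4.3) gives $\bar\rho\le C$. Consequently
$$|\bar v-\eta_r*\bar v|=|b_r*(\bar\rho-\rho)|\le Cr^2 .$$

Using (4.3) again, $\mathcal L\bar v\le\rho(e^{s+s_0-\bar v}-1)$ with $s_0=Cr^2$. So $\bar v$ is subharmonic on $\{\bar v>(s+s_0)_+\}$, which is empty as well. Inserting these bounds in (4.3) gives (4.2). ∎

### 4.2. Decorrelation and screening

From now on $s\in[-s_0,0]$. Constants may depend on $\varepsilon$, $V$, a given test function, and the radius of the ball of a local observable. They do not depend on $N$, $m$, $s$, the background, or the center of that ball. By (4.2),
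$$c\rho\le\bar\rho\le\|\Xi\|_{L^4(\mathbb P)}\le C\rho\quad\text{pointwise}.\tag{4.4}$$

Let $K_0=\eta_1*(g_m+b_1)$. Each of the kernels $K'\in\{K,K_0\}$ belongs to $\dot H_m^1$ and satisfies
$$|\nabla K'|+m|K'|\le C\langle x\rangle^{1-d}.\tag{4.5}$$

**Lemma 4.2.** *If $Y=\Xi/\rho$ or $Y=K_0*\mu_X$, then $|\operatorname{Cov}(Y(y),Y(y'))|\le C\langle y-y'\rangle^{-1/3}$.*

*Proof.* The difference $D_xY(y)$ equals $-\varepsilon K(x-y)Y(y)$ in the first case and $\varepsilon K_0(x-y)$ in the second. Take $w(x)=\langle x-y\rangle^a$ and $R=\langle y-y'\rangle$. By (4.4), (4.5) and $2a<d-2$,
$$[Y(y)]_w^2\le C\int\langle x\rangle^{2a+2-2d}dx\le C,$$
$$[Y(y')]_{1/w}^2\le C\int\langle x-y\rangle^{-2a}\langle x-y'\rangle^{2-2d}dx\le CR^{-2a}.$$
We conclude by Proposition 3.1, since $a>1/3$. ∎

The next lemma says that the gas screens a slowly varying potential $f$ down to the Debye–Hückel potential $\chi$, up to a remainder. Put
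$$j_1=g_m\langle\cdot\rangle^{-1/3},\qquad j_2=g_m\langle\cdot\rangle^{-2}.$$

**Lemma 4.3.** *Let $\chi$ be bounded, $q=\bar\rho\chi$ and $f=\chi+g_m*q$. There is a tempered $\mathcal R$ such that, for all bounded $F$,*
$$\operatorname{Cov}(F,X(f))=\frac1\varepsilon\,\mathbb E\int\chi\,\Xi\,D_xF\,dx+\operatorname{Cov}(F,\mathcal R),\tag{4.6}$$
*and, for every bounded weight $w$,*
$$[\mathcal R]_w^2\le C\int w^2\big(|q|\,(j_1*|q|)+(j_2*|q|)^2\big).\tag{4.7}$$
*Moreover, if $g_m*|q|\le Q$ and $|q|\le tQ$ for constants $Q$ and $t\le1$, then*
$$j_2*|q|\le j_1*|q|\le Ct^{1/7}Q.\tag{4.8}$$

*Proof.* Let $\mathcal R=\varepsilon^{-1}\int\chi\,\Xi+X(g_m*q)$. Applying (3.1) to $\mathbb E[FX(\chi)]$ and to $\mathbb EX(\chi)$ gives (4.6). Next,
$$D_x\mathcal R=-g_m*\big(\chi(\Xi-\bar\rho)\big)+J_2*(\chi\Xi)+J_1*(\chi\Xi).$$
In the definition of $[\mathcal R]_w$, we measure the first two terms in $\dot H^1_m$ and take the last as $h$. By Lemmas 2.1 and 4.2, the first term contributes at most
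$$C\iint w^2(y)\,g_m(y-y')\,\chi(y)\chi(y')\operatorname{Cov}(\Xi(y),\Xi(y'))\,dy\,dy'\le C\int w^2|q|\,(j_1*|q|).$$
By (2.3), (4.4) and the inequalities of Minkowski and Hölder, the other two contribute at most $C\int w^2(j_2*|q|)^2$.

For (4.8), splitting the convolution at distance $r$ gives $j_1*|q|\le C(tr^2+r^{-1/3})Q$. Take $r=t^{-3/7}$. ∎

## 5. The boundary layer and a barrier argument

Fix $x_0\in\Sigma$ and translate so that $x_0=0$. Set
$$L=\sqrt{\theta\Lambda},\qquad\varepsilon=c_d\beta^{d/2}\Lambda^{\frac{d-2}2},\qquad\lambda=\frac{\Delta V(0)}\Lambda\in(0,1],$$
$$\Sigma_N=L\Sigma,\qquad\rho_N=\frac{c_d}\Lambda\,\mu_\theta(\cdot/L).$$
We always take $N$ large. We have $\int\rho_N=\varepsilon N\le CL^d$, and (1.2) becomes
$$\log\rho_N+g*\rho_N=-\theta V(\cdot/L)+\text{const}.$$
Thus
$$-\Delta\log\rho_N=\Lambda^{-1}\Delta V(\cdot/L)-\rho_N.\tag{5.1}$$
Evaluating (5.1) at a maximum of $\rho_N$ shows that $\rho_N\le1$. So $\rho_N$ is a background.

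In the variables $y_i=Lx_i$, the pair interaction in (1.1) is $\varepsilon g$. Hence, for every $s$,
$$\text{the law of }\{Lx_i\}\text{ under }\mathbb P_{N,\beta}\text{ is }\ \mathbb P_{\rho_N,0,s}(\,\cdot\mid|X|=N).\tag{5.2}$$
Finally, (1.4) and (1.5) give
$$c\,\mathbf 1_{\Sigma_N}\le\rho_N\le C\exp\big(-c\min(\operatorname{dist}(\cdot,\Sigma_N),L)^2\big).\tag{5.3}$$

**Lemma 5.1.** *Problem (1.6) has a unique solution, and $u_*\ge0$. As $N\to\infty$, $\rho_N\to\rho_*$ locally uniformly, where $\rho_*(y)=\lambda\exp(-u_*(\sqrt\lambda\,y\cdot e_d))$ if $0\in\partial\Sigma$, and $\rho_*=\lambda$ if $0$ is interior.*

*Proof.* Let $0\in\partial\Sigma$. The functions $\zeta_N=\theta\zeta(\cdot/L)$ are nonnegative and vanish on $\Sigma_N$. Their Laplacians are locally bounded and converge almost everywhere to $\lambda\mathbf 1_{H^c}$. By Harnack's inequality and elliptic estimates, they are precompact in $C^1_{\rm loc}$. Any limit differs from $\zeta_*=\frac\lambda2(y\cdot e_d)_+^2$ by an entire harmonic function which vanishes on $H$. Hence $\zeta_N\to\zeta_*$.

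By (1.5) and (5.1), the functions $-\log\rho_N$ are also precompact, and each limit satisfies
$$\Delta u=\lambda-e^{-u}\ \text{ in }\mathbb R^d,\qquad u-\zeta_*\in L^\infty .$$
The difference $\varphi$ of two such solutions is bounded and solves $\Delta\varphi=p\varphi$, with $p\ge c\mathbf 1_H$. If $W$ is the Brownian motion generated by $\Delta$, then
$$|\varphi(y)|\le\|\varphi\|_{L^\infty}\,\mathbf E_y\exp\Big(-c\int_0^t\mathbf 1_H(W_{t'})\,dt'\Big)\longrightarrow0\quad\text{as }t\to\infty.$$
So the solution is unique, and it therefore depends only on $y\cdot e_d$. Scaling reduces it to (1.6). The case $V=|x|^2$, where $\lambda=1$, shows that $u_*\ge0$.

At an interior point the same argument applies with $\zeta_*=0$. ∎

The next estimate is the reason the mass can be removed at the boundary.

**Lemma 5.2.** *Let $c\rho_N\le\bar\rho\le C\rho_N$ and $0<m\le1$. If $\chi$ is bounded and $|(\mathcal L+\bar\rho)\chi|\le1$, then*
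$$\bar\rho\,|\chi|\le Cm^{-2}\max(m,L^{-1})\quad\text{in }\mathbb R^d.$$

*Proof.* Let $R=\min(m^{-1},cL)$ with $c$ small. Fix $y$ and put $D=\operatorname{dist}(y,\Sigma_N)$. The maximum principle gives $|\chi|\le m^{-2}$. In view of (5.3), we may therefore assume that $R$ is large and that $D\le R$.

By the interior ball condition, there is a ball $B_R(y_1)\subset\Sigma_N$ with $|y-y_1|=R+D$. Let
$$A=B_R(y_1)\setminus B_{R-1}(y_1),\qquad p=g_m*\mathbf 1_A,\qquad M=\max p.$$
The function $p$ is radial about $y_1$ and attains its maximum on $\bar A$. Since $mR\le1$, (2.1) gives $cR\le M\le CR$. The divergence theorem and $|\Delta p|\le\mathbf 1_A+m^2M$ then give $|\nabla p|\le C$ in $B_{2R}(y_1)$. In particular, $M-p(y)\le C(1+D)$.

Choose $C_1$ with $C_1\bar\rho\ge1$ on $\Sigma_N$, and let $\Psi=(M-p+C_1)/(m^2M)$. Then
$$(\mathcal L+\bar\rho)\Psi\ge1+\frac{C_1\bar\rho-\mathbf 1_A}{m^2M}\ge1 .$$
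By comparison, $|\chi(y)|\le\Psi(y)\le Cm^{-2}(1+D)/R$. Finally $(1+D)\bar\rho(y)\le C$ by (5.3). ∎

## 6. Removal of the mass and construction of the edge process

In this section $F$ is a local observable. We translate its ball to be centered at $0$, which does not affect Lemma 5.2. For $m>0$ we use the weight
$$w(x)=\exp\int_0^{|x|}\max\Big(\frac a{1+t},\kappa m\Big)dt.$$
It satisfies
$$[F]_w\le C,\qquad w^{-2}\le Cm^{-\gamma}g_m.\tag{6.1}$$
For the first bound, take $h=D_xF$. For the second, compare with (2.1), using that $w^{-2}\le|x|^{2-d+\gamma}$ when $|x|\le1/m$ and that $w^{-2}\le Cm^{2a}e^{-2\kappa m|x|}$ when $|x|\ge1/m$.

### 6.1. Dependence on the mass

**Proposition 6.1.** *For $L^{-1/\delta}\le m\le1$ and $s\in[-s_0,0]$,*
$$|\mathbb E_{\rho_N,0,s}F-\mathbb E_{\rho_N,m,0}F|\le C(m^{\delta/30}+L^{-1}).$$

*Proof.* We work under $\mathbb P_{\rho_N,m,s}$. In Steps 1 and 2 we assume $m\ge L^{-1/\delta}$, so that $\max(m,L^{-1})\le m^\delta$.

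*Step 1. Linear perturbations.* We claim that, if $|\nu|\le1$,
$$|\operatorname{Cov}(F,X(g_m*\nu))|\le Cm^{-2+\delta/30}.\tag{6.2}$$
Let $\chi$ and $\chi_+$ be the bounded solutions of $(\mathcal L+\bar\rho)\chi=\nu$ and $(\mathcal L+\bar\rho)\chi_+=|\nu|$. Let $q=\bar\rho\chi$, so that $g_m*\nu=\chi+g_m*q$. Since $|\chi|\le\chi_+$,
$$|\chi|+g_m*|q|\le\chi_++g_m*(\bar\rho\chi_+)=g_m*|\nu|.\tag{6.3}$$
So $g_m*|q|\le m^{-2}$, while $|q|\le Cm^{-2+\delta}$ by Lemma 5.2.

We apply Lemma 4.3. The first term on the right of (4.6) is $O(m^{-2+\delta})$, because $F$ is local. By (4.7) and (4.8),
$$[\mathcal R]_{1/w}^2\le Cm^{-2+\delta/7}\int w^{-2}\big(|q|+j_2*|q|\big).$$
By (6.1), the last integral is at most
$$Cm^{-\gamma}(1+\|j_2\|_{L^1})\sup(g_m*|q|)\le Cm^{-2-\gamma}\log(2/m).$$
Since $\gamma=\delta/14$, we get $[\mathcal R]^2_{1/w}\le Cm^{-4+\delta/14}\log(2/m)$. Proposition 3.1 now gives (6.2).

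*Step 2. The derivative in the mass.* Since $\partial_{m^2}g_m=-g_m*g_m$, we have $\partial_{m^2}\mathbb EF=\operatorname{Cov}(F,G)$, where
$$G=\varepsilon\sum_{\{x,y\}\subset X}(g_m*g_m)(x-y)-X(g_m*g_m*\rho_N).$$
The repulsive factor in the Gibbs density ensures that $G\in L^2$. Write $G=X(g_m*\bar v)+G'$. Since $|\bar v|\le1$, the first part is covered by (6.2).

For the second part, the identity $g_m*g_m=g_m*K_0+b_1*b_1$ gives $D_xG'=f+h$, with
$$f=g_m*\big(K_0*(\mu_X-\bar\rho)\big),\qquad h=b_1*b_1*(\mu_X-\bar\rho).$$
By Lemmas 2.1 and 4.2 and by (6.1),
$$\mathbb E\|f\|_{1/w}^2\le C\|j_1\|_{L^1}\int w^{-2}\le Cm^{-2+\frac13}\,m^{-2-\gamma}.$$
Next, $b_1*b_1\le Cg\mathbf 1_{B_2}$. Expanding the square and using (3.1) and (4.4),
$$\mathbb E[\Xi(x)h(x)^2]\le C\int_{B_2}g^2e^{-\varepsilon g_m}+C\Big(\int_{B_2}g\Big)^2\le C.$$
Thus $\mathbb E\int w^{-2}\,\Xi h^2\le Cm^{-2-\gamma}$. Altogether $[G']_{1/w}^2\le Cm^{-4+\frac13-\gamma}$, and Proposition 3.1 yields
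$$|\partial_{m^2}\mathbb E_{\rho_N,m,s}F|\le Cm^{-2+\delta/30}.\tag{6.4}$$

Moreover $|X|=m^2X(g_m*1)$, so (6.2) also gives
$$|\partial_s\mathbb E_{\rho_N,m,s}F|=|\operatorname{Cov}(F,|X|)|\le Cm^{\delta/30}.\tag{6.5}$$

*Step 3. Very small masses.* We have $g_m*g_m\le Cm^{-1}|x|^{3-d}$. Indeed, for $d=3$ the left side is $e^{-m|x|}/(8\pi m)$. For $d\ge4$, write it as $\int_0^\infty te^{-m^2t}p_t\,dt$, with $p_t$ the heat kernel, and use $te^{-m^2t}\le\sqrt t/m$.

By (4.1) and (4.2), it follows that $\mathbb E|G|\le Cm^{-1}L^{2d}$ for every $m>0$. Hence $|\partial_m\mathbb EF|\le CL^{2d}$. Also, $\mathbb EF$ is continuous at $m=0$ by dominated convergence. So it varies by at most $C/L$ on the interval $0\le m\le L^{-2d-1}=L^{-1/\delta}$.

We conclude by integrating (6.4) from $L^{-1/\delta}$ to $m$, and then (6.5) from $s$ to $0$. ∎

### 6.2. Dependence on the background

**Lemma 6.2.** *For $m>0$ and any two backgrounds $\rho,\rho'$,*
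$$|\mathbb E_{\rho,m,0}F-\mathbb E_{\rho',m,0}F|\le\frac Cm\Big(\int w^{-2}|\rho-\rho'|\Big)^{1/2}.$$

*Proof.* Sums of log-subharmonic functions are log-subharmonic. Applied to $\rho e^{|x|^2/d}$ and $\rho'e^{|x|^2/d}$, this shows that $\rho_t=(1-t)\rho+t\rho'$ is a background.

For $0<t<1$, we have $\partial_t\mathbb E_{\rho_t,m,0}F=\operatorname{Cov}(F,X(f+h))$, with
$$f=g_m*(\rho'-\rho),\qquad h=(\rho'-\rho)/\rho_t.$$
Here $|f|\le m^{-2}$ and $|h|\le1/(t(1-t))$. By Lemma 2.1 and (4.4),
$$[X(f+h)]_{1/w}^2\le C\Big(m^{-2}+\frac1{t(1-t)}\Big)\int w^{-2}|\rho-\rho'|.$$
Apply Proposition 3.1 and integrate in $t$. ∎

### 6.3. The limit process

**Proposition 6.3.** *There are processes $\Pi_\varepsilon$ and $\Pi^{\rm bulk}_\varepsilon$ for which Theorem 1 holds with (1.8) replaced by $\sqrt\lambda X$, where $X$ has law $\mathbb P_{\rho_N,0,s_N}$ and $s_N\in[-s_0,0]$ is arbitrary.*

*Proof.* *Step 1. Convergence.* Fix $m>0$, and take any sequence of backgrounds $\rho_n$ converging pointwise to $\rho_*$. Since $w^{-2}$ is integrable, Lemma 6.2 shows that $\mathbb P_{\rho_n,m,0}$ is Cauchy in total variation on each ball. The limits are consistent, and they define a point process $\mathbb P_{\rho_*,m}$ which does not depend on the sequence. Lemma 6.2 extends to such limits.

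By Lemma 5.1 and Proposition 6.1, for each ball,
$$\limsup_{N\to\infty}\ \sup_F|\mathbb E_{\rho_N,0,s_N}F-\mathbb E_{\rho_*,m}F|\le Cm^{\delta/30}.$$
Hence $\mathbb P_{\rho_N,0,s_N}$ converges locally in total variation to a process $\Pi$, and
$$|\mathbb E_\Pi F-\mathbb E_{\rho_*,m}F|\le Cm^{\delta/30},\tag{6.6}$$
uniformly in the center of the ball. In particular, $\Pi=\lim_{m\to0}\mathbb P_{\rho_*,m}$ depends only on $\varepsilon$ and $\rho_*$.

*Step 2. Universality.* Define $\Pi_\varepsilon$ and $\Pi_\varepsilon^{\rm bulk}$ as the limits obtained for $V=|x|^2$, at a boundary point and at an interior point respectively. In this case $\lambda=1$, and every $\varepsilon\le\varepsilon_0$ is reached by some $\beta$.

For $m\le\sqrt\lambda$ and $s=0$, the dilation $y\mapsto\sqrt\lambda y$ maps the gas with parameters $(\varepsilon,\rho,m)$ to the gas with parameters
$$\big(\varepsilon\lambda^{\frac{d-2}2},\ \lambda^{-1}\rho(\cdot/\sqrt\lambda),\ m/\sqrt\lambda\big).$$
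Note that $\varepsilon\lambda^{\frac{d-2}2}=\varepsilon(x_0)$. For small $t>0$, both $\rho_*e^{-t|y|^2}$ and its image are backgrounds. Letting $t\to0$ and then $m\to0$ identifies the dilation of $\Pi$ with $\Pi_{\varepsilon(x_0)}$, or with $\Pi^{\rm bulk}_{\varepsilon(x_0)}$ at an interior point.

*Step 3. Properties.* Take $\lambda=1$. Since $\mathbb P_{\rho_*,m}$ does not depend on the approximating sequence, it has all the symmetries of $\rho_*$. This gives (i) and the invariance in (iv).

By (4.1) and (4.2), the number of points in a ball has all its moments bounded uniformly in $N$. So the correlation measures converge, and (ii) follows from the same two formulas.

Property (iii) follows by passing to the limit in Proposition 3.1, used with $m=0$ and the weight $\langle x-y\rangle^a$.

Finally, $\rho_*(\cdot-te_d)\to1$ pointwise as $t\to\infty$. Indeed, $u_*$ is convex and bounded near $-\infty$, so its limit there must be $0$ by (1.6). Lemma 6.2 and (6.6) then give (iv). ∎

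## 7. Fluctuations and the canonical ensemble

Here $m=0$. We first choose $s_N$. The average of $\bar v=g*(\bar\rho-\rho_N)$ over a large sphere, divided by the value of $g$ there, tends to
$$\int(\bar\rho-\rho_N)=\varepsilon(\mathbb E|X|-N).$$
By Proposition 4.1, this is nonnegative for $s=0$ and nonpositive for $s=-s_0$. By continuity, we can fix $s_N\in[-s_0,0]$ with $\mathbb E|X|=N$. We write $\mathbb P=\mathbb P_{\rho_N,0,s_N}$.

### 7.1. Gaussian fluctuations

For $f\in C^2_c$, let
$$f_\ell=\ell^{1-d/2}f(\cdot/\ell),\qquad Y_N=X(f_\ell)-\mathbb EX(f_\ell).$$

**Proposition 7.1.** *Let $N,\ell\to\infty$. Suppose either that $\ell=L$ and $A=\Sigma$, or that $\ell/L\to0$, $0\in\partial\Sigma$ and $A=H$. Then $Y_N$ converges in law to a centered Gaussian of variance $\varepsilon^{-1}\mathcal D_A(f)$.*

*Proof.* *Step 1. The screened potential.* Let $\chi$ attain
$$I_N:=\min_{\varphi\in\dot H^1}\int|\nabla(f_\ell-\varphi)|^2+\bar\rho\varphi^2 .$$
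Put $q=\bar\rho\chi$ and $\nu=-\Delta f_\ell$. Then
$$(-\Delta+\bar\rho)\chi=\nu,\qquad f_\ell=\chi+g*q,\qquad I_N=\int qf_\ell.$$
Let $Q=\ell^{1-d/2}$. As in (6.3), $|\chi|+g*|q|\le g*|\nu|\le CQ$. Averaging the first of these inequalities over large spheres gives $\int|q|\le\int|\nu|\le C/Q$.

Also $|(-\Delta+\ell^{-2}+\bar\rho)\chi|\le CQ\ell^{-2}$. Lemma 5.2 with mass $1/\ell$ therefore gives $|q|\le CQ/\ell$.

*Step 2. The characteristic function.* We have $j_2*j_2\le Cj_1$, since the left side is $O(g)$ near the origin and $O(|x|^{-d}\log|x|)$ at infinity. Proposition 3.1 and Lemma 4.3, with $w=1$, give
$$\operatorname{Var}\mathcal R\le C\int|q|\,(j_1*|q|)\le C\ell^{-1/7}.$$
By Lemma 4.2, for every $r\ge1$,
$$\operatorname{Var}\int\chi f_\ell\,\Xi\le CQ^2\iint\frac{|q(y)||q(y')|}{\langle y-y'\rangle^{1/3}}\,dy\,dy'\le C\big(Q^2r^d\ell^{-1}+r^{-1/3}\big),$$
so this variance tends to $0$. Moreover $\int|q|f_\ell^2\le CQ\to0$.

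Apply (4.6) to $F=e^{itY_N}$, for which $D_xF=F\,(itf_\ell(x)+O(t^2f_\ell(x)^2))$. We find
$$\partial_t\mathbb Ee^{itY_N}=-t\,\varepsilon^{-1}I_N\,\mathbb Ee^{itY_N}+o(1),$$
locally uniformly in $t$. It remains to show that $I_N\to\mathcal D_A(f)$.

*Step 3. The variance.* After rescaling,
$$I_N=\min_{\varphi\in\dot H^1}\int|\nabla(f-\varphi)|^2+\ell^2\bar\rho(\ell x)\varphi^2\,dx .$$
By (4.4) and (5.3), the coefficient $\ell^2\bar\rho(\ell x)$ tends to $\infty$ locally uniformly in the interior of $A$, and to $0$ locally uniformly outside $\bar A$.

The minimizers are bounded in $\dot H^1$, and their weak limits vanish on $A$. Hence $\liminf I_N\ge\mathcal D_A(f)$. For the reverse inequality, test with $\varphi\in C_c^\infty(\mathbb R^d\setminus\bar A)$. Such functions are dense among the elements of $\dot H^1$ which vanish on $A$, because $\partial A$ is $C^{1,1}$. ∎

*Proof of Theorem 2(a).* Take $V=|x|^2$ and any sequence $\ell_k\to\infty$. By Proposition 6.3 and the moment bounds, we can choose $N_k$ so large that $\ell_k/L\to0$, and that the law (in total variation) and the mean of $X(f_{\ell_k})$ under $\mathbb P$ are within $1/k$ of those under $\Pi_\varepsilon$. Now apply Proposition 7.1. ∎

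### 7.2. Fixing the number of particles

Let $\tau=L^{d/2-1}$ and $Z=(|X|-N)/\tau$. Choose $\xi\in C^\infty_c$ equal to $1$ within distance $1$ of $\Sigma$. By (1.3)–(1.5),
$$\int_{\{\xi(\cdot/L)\ne1\}}\rho_N\le CL^de^{-(\theta-1)\alpha}\longrightarrow0 .\tag{7.1}$$
So $Z$ differs from $X(\xi_L)-\mathbb EX(\xi_L)$ by $o(1)$ in $L^1$.

From now on $\ell=L$. By Proposition 7.1 applied to linear combinations of $f$ and $\xi$, the pair $(Y_N,Z)$ converges in law to a centered Gaussian vector $(Y_\infty,Z_\infty)$ with
$$\operatorname{Var}(Y_\infty+tZ_\infty)=\varepsilon^{-1}\mathcal D_\Sigma(f+t),\qquad\operatorname{Var}Z_\infty=\varepsilon^{-1}\mathcal D_\Sigma(1)>0.\tag{7.2}$$

To condition on $Z=0$, we need a local form of this limit. Fix a ball $B\subset\Sigma_N$ of radius $cL$, at distance at least $cL$ from the origin.

**Lemma 7.2.** *Suppose that $\|F\|_{L^4(\mathbb P)}\le C$ and that $|D_xF|\le C|F|/\tau$ for $x\in B$. Then $p_F(n):=\tau\,\mathbb E[F\mathbf 1_{|X|=n}]$ satisfies*
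$$|p_F(n)|\le C,\qquad|p_F(n)-p_F(n')|\le C\big(|n-n'|/\tau\big)^{1/4}.$$

*Proof.* Let $\varphi=\mathbf 1_B/\int_B\bar\rho$. The variables $U=\int\varphi\,d\mu_X$ and $U'=\int\varphi\,\Xi$ both have mean $1$. By Proposition 3.1, (4.4) and (4.5),
$$\operatorname{Var}U\le C\int\varphi^2\le C\tau^{-2},\qquad\operatorname{Var}U'\le C\big\||x|^{1-d}*\varphi\big\|_{L^2}^2\le C\tau^{-2}.$$
For $I=(n,n']$, identity (3.1) gives
$$\mathbb E\big[F\,\mathbf 1_I(|X|)\,U\big]=\mathbb E\Big[\mathbf 1_I(|X|+1)\Big(FU'+\int\varphi\,\Xi\,D_xF\,dx\Big)\Big].$$
The last integral is at most $C|F|U'/\tau$ in absolute value. Replacing $U$ and $U'$ by $1$ and using Hölder's inequality, we get
$$|p_F(n')-p_F(n)|\le C\,\mathbb P(n\le|X|\le n')^{1/4}.$$
Letting $n'\to\infty$ gives $|p_F|\le C$. For $F=1$ this says that $\mathbb P(|X|=n)\le C/\tau$, and the second bound follows. ∎

Let $\Theta$ be a Lipschitz probability density supported in $[-r,r]$. For $F$ as in the lemma, a Riemann sum gives
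$$p_F(N)=\mathbb E[F\,\Theta(Z)]+O(r^{1/4})+o(1)\quad\text{as }N\to\infty,\tag{7.3}$$
uniformly in $F$. Taking $F=1$ and then $r\to0$, we see that $p_1(N)$ converges to the density of $Z_\infty$ at $0$, which is positive. By (5.2), the expectation of $F$ under $\mathbb P_{N,\beta}$ is $p_F(N)/p_1(N)$.

*Proof of Theorem 1.* Let $F$ be a local observable in a fixed ball. For large $N$ we have $D_xF=0$ on $B$, so (7.3) applies.

The difference $G:=D_x\Theta(Z)$ does not depend on $x$, and $|G|\le C_\Theta/\tau$. Decompose it as $G\,\xi(x/L)+G\,(1-\xi(x/L))$, and take $w=\langle x\rangle^a$. The gradient of $\xi(\cdot/L)$ is supported at distance at least $L$ from the origin. With (7.1), this gives
$$[\Theta(Z)]_{1/w}^2\le C_\Theta\,\tau^{-2}L^{d-2-2a}+o(1)\longrightarrow0.$$
By Proposition 3.1, $\operatorname{Cov}(F,\Theta(Z))\to0$ uniformly in $F$. So (7.3) gives
$$p_F(N)=p_1(N)\,\mathbb EF+O(r^{1/4})+o(1).$$
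Since $r$ is arbitrary, $p_F(N)/p_1(N)-\mathbb EF\to0$ uniformly in $F$. The theorem follows from Proposition 6.3. ∎

*Proof of Theorem 2(b).* Fix $t\in\mathbb R$ and let $F=e^{tY_N}$. Then $|D_xF|\le CF/\tau$.

Since $\Delta f_L\to0$ uniformly, $ze^{t'f_L}$ is an activity for $|t'|\le4|t|$ and large $N$. Proposition 3.1 then bounds $\partial_{t'}^2\log\mathbb Ee^{t'Y_N}$, and so $\|F\|_{L^4}\le C$.

We may thus use (7.3), and pass to the limit in $\mathbb E[F\Theta(Z)]$ by uniform integrability. Letting $r\to0$ and using (7.2),
$$\frac{p_F(N)}{p_1(N)}\longrightarrow\mathbb E\big[e^{tY_\infty}\mid Z_\infty=0\big]=\exp\Big(\frac{t^2}{2\varepsilon}\min_{t'\in\mathbb R}\mathcal D_\Sigma(f+t')\Big).$$
Hence, under $\mathbb P_{N,\beta}$, the variable $Y_N$ converges in law to this Gaussian, and its mean tends to $0$. Finally, $X(f_L)=\tau^{-1}\sum_if(x_i)$ and $\tau^2/\varepsilon=N^{1-2/d}/(c_d\beta)$. ∎
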